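# The Kadison–Singer paving theorem on ℓ^p and on symmetric sequence spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for 1 < p < ∞ every zero-diagonal operator on ℓ^p can be paved, with a number of blocks independent of the dimension. The same holds on every symmetric sequence space with nontrivial Boyd indices. Consequently, every character of the diagonal algebra has a unique norm-one extension to B(ℓ^p). The proof constructs estimates at two exponents where the operator need not be bounded, and interpolates between them. It does not use the Marcus–Spielman–Srivastava theorem.

## 1. Introduction

Write $P_I$ for the coordinate projection onto $I$. The paving problem asks whether, for a zero-diagonal matrix $T$, the coordinates can be split into boundedly many sets $I$ with $\|P_ITP_I\|\le\varepsilon\|T\|$. For the operator norm on $\ell^2$ this is Anderson's form [1] of the Kadison–Singer problem. We solve the problem for the operator norm on $\ell^p$.

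### Previous results

- The case $p=2$ is the theorem of Marcus, Spielman and Srivastava [11]. Algorithmic proofs appeared in 2026 [8, 9].
- The cases $p=1,\infty$ reduce to the classical paving of nonnegative matrices; see [2, 5].
- For general $p$, Bourgain and Tzafriri [4, 5] proved that there is **one** set $I$ of proportional size with $\|P_ITP_I\|$ small. Iterating gives a paving of $\ell^p_n$ by $O_{p,\varepsilon}(\log n)$ blocks.
- Schechtman [14] raised the question of paving in other matrix norms, and proved it for the Schatten norms with $2<p<\infty$.
- Following Reis and Rothvoss [13], Dai and Kosov [7] recently extended Weaver-type selection to the sums $\sum_i|\langle v_i,x\rangle|^p$ for $p\le2$. They assume that $(v_i)$ is a Euclidean tight frame of relatively short vectors, and their theorem does not treat general operators on $\ell^p$.

To my knowledge, dimension-free paving was not known for any $p\notin\{1,2,\infty\}$.

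### New results

Scalars may be real or complex.

**Theorem A.** For $1<p<\infty$ there is a constant $c_p$ with the following property. Let $0<\varepsilon<1$, and let $T$ be a bounded zero-diagonal operator on $\ell^p$ or $\ell^p_n$. Then the coordinates can be partitioned into at most $(2/\varepsilon)^{c_p}$ sets $I$, each satisfying
$$\|P_ITP_I\|\le\varepsilon\|T\|.$$

A *symmetric norm* $X$ is a norm on finitely supported sequences that is invariant under permutations and under multiplication of coordinates by unimodular scalars. Let $X'$ be its dual norm, and let $\|T\|_X$ denote the operator norm. Let $D_m$ be the operator that repeats each coordinate $m$ times. For $0<\theta\le1/2$ and $A\ge1$, say that $X$ has *class $(\theta,A)$* if
$$\|D_m\|_X\le Am^{1-\theta}\quad\text{and}\quad\|D_m\|_{X'}\le Am^{1-\theta}\qquad(m\ge1).$$

Having some such class means that the Boyd indices are nontrivial. The space $\ell^p$ has class $(\theta,1)$ whenever $\theta\le1/p\le1-\theta$. Other examples are the reflexive Orlicz sequence spaces and the Lorentz spaces $\ell^{p,s}$ with $1<p<\infty$ and $1\le s\le\infty$, suitably normed.

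**Theorem B.** There is $c=c(\theta,A)$ such that, for $0<\varepsilon<1$, every zero-diagonal $n\times n$ matrix $T$ admits a partition of $[n]$ into at most $(2/\varepsilon)^c$ sets $I$ with
$$\|P_ITP_I\|_X\le\varepsilon\|T\|_X$$
simultaneously for all symmetric norms $X$ of class $(\theta,A)$.

**Corollary C.** Let $1<p<\infty$, with complex scalars, and let $\Delta(T)$ denote the diagonal of $T\in B(\ell^p)$.

1. For $0<\varepsilon<1$ there are $r\le(2/\varepsilon)^{c_p}$ and a diagonal isometry $U$ with
$$\Big\|\frac1r\sum_{k=1}^rU^kTU^{-k}-\Delta(T)\Big\|\le2\varepsilon\|T\|.$$
2. Every character $\chi$ of the diagonal algebra $\ell^\infty$ has exactly one norm-one linear extension to $B(\ell^p)$, namely $\chi\circ\Delta$.
3. If $|T_{jj}|\ge1$ for all $j$, the coordinates split into at most $(8\|T\|)^{c_p}$ sets on each of which the compression of $T$ has an inverse of norm at most $2$.

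The exponent $c_p$ is not optimized. The proof does not keep it bounded as $p\to1$ or $p\to\infty$.

### Method

The starting point is an idea of Phillips [12]. He proves Powers' averaging property for group algebras on $\ell^p$, Orlicz and Lorentz spaces by obtaining the estimate at other exponents and interpolating. Paving is also an averaging property, as Corollary C(1) shows.

The obstacle is that group elements are isometries of every $\ell^s$, whereas our $T$ may be bounded at only one exponent. So the endpoints have to be constructed. We find a partition with the following property. Every flat vector $\xi$ supported in one block has a small correction $\tilde\xi$, not confined to that block, such that $T(\xi-\tilde\xi)$ is small in $\ell^\sigma$ for a large $\sigma$. The same statement for the transpose supplies the other endpoint. After interpolation, the corrections are absorbed using the boundedness of $T$ on the original space.

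The partition comes from a sampling inequality. Its proof uses random rounding in the spirit of Maurey's empirical method, and the local lemma over connected sets, as in Bilu and Linial [3]. Dai and Kosov [7] also combine multiscale rounding with the local lemma, obtaining locality from a consequence of [11]. Here locality comes from counting spanning trees.

## 2. Admissible matrices

Until Section 7, all matrices are real and $n\times n$. Fix $\theta\in(0,1/2]$ and define conjugate exponents $\sigma,\gamma$ by
$$1/\sigma=\theta/2,\qquad1/\gamma=1-\theta/2.$$
The letter $C$ denotes constants depending only on $\theta$. Parts of a partition may be empty.

Write $x^*$ for the decreasing rearrangement of $|x|$. For a nonnegative matrix $K$, put $K_i(F)=\sum_{j\in F}K_{ij}$ and $K(E,F)=\sum_{i\in E}K_i(F)$. Set
$$\omega(m,l)=\max(m,l)^{1-\theta}\min(m,l)^\theta.$$
This function is nondecreasing in each variable.

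Call $B=(b_{ij})$ **admissible** if
$$|\langle Bu,v\rangle|\le\omega(|E|,|F|)\quad\text{whenever }|u|\le1_F,\ |v|\le1_E.\tag{1}$$
Call $B$ **$\eta$-thin** if $(b_{ij}^2)=K^{\rm row}+K^{\rm col}$, where both summands are nonnegative, $K^{\rm row}$ has row sums at most $\eta$, and $K^{\rm col}$ has column sums at most $\eta$. Both properties pass to the transpose $B^t$ and to the compressions $P_JBP_J$.

**Lemma 1.** Let $B$ be admissible and let $K=(b_{ij}^2)$.

(a) If $|u|\le\Lambda1_F$ and $0<t\le\Lambda$, then $\#\{i:|(Bu)_i|>t\}\le(\Lambda/t)^{1/\theta}|F|$.

(b) The $m$-th largest of the numbers $K_i(F)$ is at most $2\omega(m,|F|)^2/m^2$.

(c) $K(E,F)\le36\,\omega(|E|,|F|)$.

(d) Let $0<\alpha\le1$ and $L=(36/\alpha)^{1/\theta}$. Then
$$K=LM+K^{\rm row}+K^{\rm col}$$
with nonnegative summands, where $M$ has row and column sums at most $1$, $K^{\rm row}$ has row sums at most $\alpha$, and $K^{\rm col}$ has column sums at most $\alpha$.

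*Proof.* (a) If the count $m$ exceeds $|F|$, then (1) gives $tm\le\Lambda m^{1-\theta}|F|^\theta$.

(b) Let $E$ index the $m$ largest values, and let $\xi$ consist of independent random signs on $F$. Khintchine's inequality and (1) give
$$\sum_{i\in E}K_i(F)^{1/2}\le\sqrt2\,\mathbb E\sum_{i\in E}|(B\xi)_i|\le\sqrt2\,\omega(m,|F|).$$

(c) Let $h(N)$ be the maximum of $K(E,F)$ over $|E|,|F|\le N$. Then $h(1)\le1$. Suppose $|E|,|F|\le2N$. By (b), all but the $N$ heaviest rows of the rectangle $E\times F$ have sum at most $8$. The same holds for columns. Hence $h(2N)\le h(N)+16N$, and so $h(N)\le32N$ for all $N$.

By symmetry assume $|E|\ge|F|=N$. Separating the $N$ heaviest rows and using (b),
$$K(E,F)\le32N+2\sum_{N<m\le|E|}(N/m)^\theta\le32N+4N^\theta|E|^{1-\theta}.$$

(d) We have $36\,\omega(m,l)\le\alpha m$ if $m\ge Ll$. Otherwise $36\,\omega(m,l)\le36L^{1-\theta}l\le Ll$. Thus $K(E,F)$ is bounded both by $\alpha|E|+L|F|$ and by $L|E|+\alpha|F|$.

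We use the following case of the max-flow min-cut theorem. A nonnegative matrix whose sum over every rectangle $E\times F$ is at most $a|E|+b|F|$ is the sum of two nonnegative matrices, one with row sums at most $a$ and the other with column sums at most $b$. (Each entry sends its mass to its row, of capacity $a$, or to its column, of capacity $b$.)

The first bound gives $K=K^{\rm row}+K'$, where $K'$ has column sums at most $L$. The second bound, applied to $K'\le K$, gives $K'=LM+K^{\rm col}$. ∎

**Lemma 2.** For $0<\eta\le1$ there is $r_0=r_0(\theta,\eta)$ such that every admissible zero-diagonal $B$ admits a partition into $r_0$ sets $J$ for which $P_JBP_J$ is $\eta$-thin.

*Proof.* Apply Lemma 1(d) with $\alpha=\eta/2$, and put $r_0=\lceil2L/\alpha\rceil$. The matrix $M$ has zero diagonal. Choose an $r_0$-coloring that minimizes the total $(M+M^t)$-weight of monochromatic pairs. Every index has weight at most $2/r_0$ to its own class, since otherwise recoloring it would lower the total. Within each class, $LM+K^{\rm row}$ therefore has row sums at most $\eta$. ∎

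**Lemma 3.** Let $B$ be admissible. Fix sets $J_i\subset F$ for $i\in[n]$, and put $V_i=K_i(J_i)$. Let $Y_j$, $j\in F$, be independent centered random variables with $|Y_j|\le\Lambda$. For $t>0$ and $0<\beta\le1$,
$$\mathbb E\,\#\Big\{i:\Big|\sum_{j\in J_i}b_{ij}Y_j\Big|>t\Big\}\le\#\{i:V_i>\beta\}+C\beta(\Lambda/t)^{\sigma+2}|F|.$$

*Proof.* By Hoeffding's inequality, row $i$ is counted with probability at most
$$2\exp\big(-t^2/(2\Lambda^2V_i)\big)\le C(\Lambda/t)^{\sigma+2}V_i^{1+1/\theta}.$$
By Lemma 1(b),
$$\sum_{V_i\le\beta}V_i^{1+1/\theta}\le\beta\Big(|F|+2^{1/\theta}\sum_{m>|F|}(|F|/m)^2\Big)\le C\beta|F|.\qquad∎$$

The next lemma splits any set of columns into pieces from a fixed family. Each row sees only exponentially many pieces of a given size.

**Lemma 4.** Let $B$ be admissible, $0<\beta\le1$ and $\lambda=(\beta/108)^{\sigma+2}$. There is a family of nonempty sets $G\subset[n]$, called *clusters*, with associated sets $R_G\subset[n]$, such that:

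(i) $|R_G|\le|G|/\lambda$.

(ii) For each $i$ and $m$, at most $(6/\lambda)^m$ clusters of size $m$ have $i\in R_G$.

(iii) Every $F\subset[n]$ has a partition $\pi(F)$ into clusters such that at most $4|F|$ indices $i$ satisfy
$$V_i:=\sum_{G\in\pi(F):\ i\notin R_G}K_i(G)>\beta.$$

*Proof.* Apply Lemma 1(d) with $\alpha=\beta/3$, and note that $(3L/\beta)^2\le1/\lambda$. The symmetric matrix $Q=M^tM$ has row sums at most $1$.

Call a nonempty set $G$ a cluster if $Q(S,G\setminus S)\ge\lambda$ for every nonempty proper subset $S$ of $G$. In particular, singletons are clusters. Put $R_G=\{i:M_i(G)\ge\lambda\}$. Then (i) follows from $\sum_iM_i(G)\le|G|$.

(ii) Regard $Q$ as a system of edge weights. Let $\tau(G)$ be the sum, over all spanning trees on $G$, of the product of their edge weights. We claim that a weighted graph on $m$ vertices, all of whose cuts weigh at least $\lambda$, has $\tau\ge(\lambda/2)^{m-1}$. For $m\ge2$ its total edge weight is at least $m\lambda/2$, and contracting an edge preserves the cut condition. So the claim follows by induction from the identity
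$$(m-1)\tau(G)=\sum_eQ_e\,\tau(G/e).$$

There are $m^{m-2}$ labeled trees on $m$ vertices. Fix one, and sum its weight over all maps of its vertices into $[n]$ that send the first vertex to $j$. Removing leaves one at a time shows that this sum is at most $1$. Hence
$$\sum_{G\ni j,\ |G|=m}\tau(G)\le\frac{m^{m-2}}{(m-1)!}\le e^{m-1}.$$
So $j$ lies in at most $(2e/\lambda)^{m-1}$ clusters of size $m$. The count in (ii) is therefore at most
$$\lambda^{-1}\sum_jM_{ij}(2e/\lambda)^{m-1}\le(6/\lambda)^m.$$

(iii) Starting from $F$, repeatedly split any part that has a cut of weight less than $\lambda$. After at most $|F|$ splits we reach a partition $\pi(F)$ into clusters. It satisfies $\sum_{G\ne G'}Q(G,G')\le2\lambda|F|$, where the sum is over ordered pairs of parts.

Let $U_i$ be the sum of those $M_i(G)$, $G\in\pi(F)$, that are less than $\lambda$. Then
$$\sum_iU_i^2\le\lambda\sum_iM_i(F)+\sum_{G\ne G'}\sum_iM_i(G)M_i(G')\le3\lambda|F|.$$
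Also $V_i\le LU_i+\beta/3+K^{\rm col}_i(F)$. The first term exceeds $\beta/3$ for at most $3|F|$ indices. The last term exceeds $\beta/3$ for at most $|F|$ indices. ∎

## 3. Dictionaries and the local lemma

A *dictionary* is a finite index set $\mathcal D$, together with a vector $f_a\in\mathbb R^n$ and a cost $c_a\ge0$ for each $a\in\mathcal D$. Its *density* is
$$\rho(\mathcal D)=\max_i\sum_{a:\ f_a(i)\ne0}e^{-c_a}.$$
Two distinct indices are *adjacent* if the supports of their vectors meet.

Let $\kappa>0$, and let $\varphi:\mathbb R\to\mathbb R$ satisfy $\varphi(0)=0$. Define a new dictionary $\mathcal D[\varphi,\kappa]$, indexed by the nonempty connected subsets $S\subset\mathcal D$, by
$$f_S=\varphi\circ\sum_{a\in S}f_a,\qquad c_S=\sum_{a\in S}\big(c_a+\kappa|\operatorname{supp}f_a|\big).\tag{2}$$
For an arbitrary subset $\mathcal S\subset\mathcal D$, the vectors $f_S$ attached to its connected components have disjoint supports, and their sum is $\varphi\circ\sum_{a\in\mathcal S}f_a$.

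**Lemma 5.** If $\rho(\mathcal D)\le\kappa$, then $\rho(\mathcal D[\varphi,\kappa])\le\kappa$.

*Proof.* This is the usual cluster-expansion induction; compare [10]. Put $s_a=|\operatorname{supp}f_a|$ and $w_a=e^{-c_a-\kappa s_a}$. Let $W_d(a)$ be the sum of $\prod_{b\in S}w_b$ over connected sets $S\ni a$ with $|S|\le d$. We claim that $W_d(a)\le e^{-c_a}$.

This is clear for $d=1$. Each component of $S\setminus\{a\}$ contains a neighbor of $a$, and different components contain different neighbors. By induction,
$$W_{d+1}(a)\le w_a\prod_{b\sim a}(1+W_d(b))\le w_a\exp\Big(\sum_{b\sim a}e^{-c_b}\Big)\le w_ae^{\kappa s_a}=e^{-c_a}.$$
If $f_S(i)\ne0$, then $S$ contains some $a$ with $f_a(i)\ne0$. Summing the claim over these $a$ proves the lemma. ∎

**Lemma 6.** Suppose $\rho(\mathcal D)\le1/(2r^2)$, and let $R_a\subset\operatorname{supp}f_a$ for each $a$. Then $[n]$ has a partition into $r$ sets $I$ such that
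$$|I\cap R_a|\le3|R_a|/r+c_a\quad\text{for all }I\text{ and }a.$$

*Proof.* Discard the empty sets $R_a$, and color $[n]$ independently and uniformly with $r$ colors. For each color class, $\mathbb E\,e^{|I\cap R_a|}\le e^{2|R_a|/r}$. So the event that the inequality for $a$ fails for some class has probability at most $x_ae^{-|R_a|/r}$, where $x_a=re^{-c_a}\le1/2$.

This event depends only on the colors in $R_a$. Moreover,
$$\prod_{b:\ R_b\cap R_a\ne\emptyset}(1-x_b)\ge\exp\big(-2r\rho(\mathcal D)|R_a|\big)\ge e^{-|R_a|/r}.$$
Thus each bad event has probability at most $x_a\prod(1-x_b)$, the product being over its neighbors. By the Lovász local lemma, some coloring avoids all the bad events. ∎

## 4. The sampling inequality

Put $\Psi(z)=\sum_i\min(1,|z_i|^\sigma)$.

**Proposition 7.** For $\delta>0$ there are $r$ and $\eta>0$, depending only on $\theta$ and $\delta$, with the following property. Every admissible $\eta$-thin $B$ admits a partition of $[n]$ into $r$ sets $I$ such that, for all $u\in\mathbb R^n$,
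$$\#\{i\in I:|(Bu)_i|>1\}\le\delta H(u),\qquad H(u):=\|u\|_1+|\operatorname{supp}u|+\Psi(Bu).$$

*Proof.* **Step 1: the partition.** For $k\ge2$ put
$$t_k=4^{-k},\qquad\beta_k=(t_{k+1}/2^k)^{\sigma+2},\qquad\lambda_k=(\beta_k/108)^{\sigma+2}.$$
Choose $\nu=\nu(\theta)\ge1$ so large that $\kappa_k=2^{-\nu k}$ satisfies
$$\kappa_k\le\lambda_k,\qquad\kappa_k(2^{k+1}/t_{k+3})^\sigma\le2^{-k}\qquad(k\ge2).\tag{3}$$
Fix an integer $r\ge6\cdot4^\sigma/\delta$. Let $k_0\ge2$ satisfy $\kappa_{k_0}\le1/(2r^2)$. We will take $k_0$ large in terms of $\theta$ and $\delta$, and then $\eta$ small in terms of $\theta$ and $k_0$.

Let $k_1>k_0$. It suffices to find a partition that works for all $u$ with $\|u\|_1\le2^{k_1}/4$. Indeed, our parameters do not depend on $k_1$, and one of the finitely many partitions must occur for arbitrarily large $k_1$.

For each $k$, apply Lemma 4 with $\beta=\beta_k$, and write $\pi_k$ for the partitions in (iii). Define a dictionary $\mathcal A_k$ indexed by the pairs $(G,\xi)$, where $G$ is a cluster and $\xi\in\{\pm1\}^G$ is extended by zero. The pair has
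$$\text{vector }f=2^kP_{R_G}B\xi,\qquad\text{cost }c=|G|\log\frac{36}{\lambda_k\kappa_k}.$$
By Lemma 4(ii), $\rho(\mathcal A_k)\le\sum_{m\ge1}(\kappa_k/3)^m\le\kappa_k/2$. By Lemma 4(i) and (3),
$$c+\kappa_k|\operatorname{supp}f|\le Ck|G|.\tag{4}$$

Let $\varphi_k(x)=x\,1_{\{|x|>t_k\}}$. Set $\mathcal D_{k_1}=\emptyset$ and, recursively,
$$\mathcal D_k=(\mathcal D_{k+1}\sqcup\mathcal A_k)[\varphi_k,\kappa_k]\qquad(k_0\le k<k_1).$$
Since $\kappa_{k+1}\le\kappa_k/2$, Lemma 5 gives $\rho(\mathcal D_k)\le\kappa_k$. Take the partition given by Lemma 6 for $\mathcal D_{k_0}$ and the sets $R_a=\{i:|f_a(i)|>1/2\}$. It does not depend on $u$.

**Step 2: rounding.** Fix $u\ne0$ with $\|u\|_1\le2^{k_1}/4$, and write $H=H(u)$. Obtain $u^{k_0}$ by rounding the coordinates of $u$, independently and without bias, to adjacent multiples of $2^{k_0}$. Coordinates that are already multiples are left unchanged.

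Given $u^k\in(2^k\mathbb Z)^n$, let $F_k$ be the set of $j$ for which $2^{-k}u^k_j$ is odd. Let $\xi^k$ consist of fresh independent random signs on $F_k$, and put
$$u^{k+1}=u^k-2^k\xi^k.$$
Then $\mathbb Eu^k=u$, no coordinate crosses zero, and zero coordinates stay zero. In particular $\mathbb E\|u^k\|_1=\|u\|_1$. It follows that
$$|u^k-u|\le2^k1_{\operatorname{supp}u},\qquad\mathbb E|F_k|\le\mathbb E|\operatorname{supp}u^k|\le2^{-k}\|u\|_1.\tag{5}$$

For $k_0\le k<k_1$ define
$$h_k=\sum_{G\in\pi_k(F_k)}2^kP_{R_G}BP_G\xi^k,\qquad Z_k=\{i:|(2^kB\xi^k-h_k)_i|>t_{k+1}\}.$$
We have $(2^kB\xi^k-h_k)_i=2^k\sum_{j\in J_i}b_{ij}\xi^k_j$, where $J_i$ is the union of the clusters $G\in\pi_k(F_k)$ with $i\notin R_G$. Apply Lemma 3 and Lemma 4(iii) conditionally on $u^k$. By the choice of $\beta_k$, they give $\mathbb E|Z_k|\le C\,\mathbb E|F_k|$.

Next let $Z_*=\{i:|(B(u-u^{k_0}))_i|>1/8\}$ and $F=\operatorname{supp}u$. Assume $\eta\le1/4$. By thinness, $K_i(F)>2\sqrt\eta$ for at most $\sqrt\eta\,|F|$ indices. Lemma 3 with $\beta=2\sqrt\eta$ gives
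$$\mathbb E|Z_*|\le C\sqrt\eta\,2^{(k_0+3)(\sigma+2)}|F|.$$
Choose $\eta$ so that this is at most $2^{-k_0}|F|$.

Put $Z=Z_*\cup\bigcup_kZ_k$. By (5), the expectation of $|Z|+\sum_kk|F_k|$ is at most $Ck_02^{-k_0}H$, and $\mathbb P(u^{k_1}\ne0)\le1/4$. By Markov's inequality we may fix an outcome with
$$u^{k_1}=0,\qquad|Z|+\sum_{k_0\le k<k_1}k|F_k|\le Ck_02^{-k_0}H.\tag{6}$$

**Step 3: reconstruction.** Set $g_{k_1}=0$ and $g_k=\varphi_k\circ(g_{k+1}+h_k)$. We claim that, for $i\notin Z$,
$$|g_k(i)-(Bu^k)_i|\le2t_k,\qquad g_k(i)\ne0\ \Longrightarrow\ |(Bu^k)_i|>t_{k+1}.\tag{7}$$
This holds for $k=k_1$. If it holds for $k+1$, then
$$|(g_{k+1}+h_k-Bu^k)_i|\le3t_{k+1}=\tfrac34t_k,$$
and both assertions for $k$ follow from the definition of $\varphi_k$.

By (7), (5) and Lemma 1(a),
$$\begin{aligned}|\operatorname{supp}g_k|&\le|Z|+\#\{|Bu|>t_{k+2}\}+\#\{|B(u^k-u)|>t_{k+2}\}\\&\le|Z|+(2^k/t_{k+2})^\sigma H.\end{aligned}\tag{8}$$

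The vector $h_k$ is a sum over distinct indices of $\mathcal A_k$. By downward induction and the remark after (2), $g_k$ is a sum of disjointly supported vectors from $\mathcal D_k$. By (2) and (4), their total cost $\Gamma_k$ satisfies $\Gamma_{k_1}=0$ and
$$\Gamma_k\le\Gamma_{k+1}+\kappa_k|\operatorname{supp}g_{k+1}|+Ck|F_k|.$$
Summing over $k$ and using (3), (6) and (8), we get
$$\Gamma_{k_0}\le Ck_02^{-k_0}H.$$

**Step 4: conclusion.** Let $R=\{i:|g_{k_0}(i)|>1/2\}$. This is a disjoint union of sets $R_a$ with total cost $\Gamma_{k_0}$. So every part $I$ satisfies $|I\cap R|\le3|R|/r+\Gamma_{k_0}$.

Outside $Z$ we have $|g_{k_0}-Bu|\le2t_{k_0}+1/8\le1/4$. Hence $\{|Bu|>1\}\subset R\cup Z$ and $|R|\le|Z|+4^\sigma H$. Therefore
$$\#\{i\in I:|(Bu)_i|>1\}\le\big(3\cdot4^\sigma/r+Ck_02^{-k_0}\big)H.$$
This is at most $\delta H$ when $k_0$ is large enough. ∎

## 5. The endpoint estimates

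Grouping together the coordinates whose rank in absolute value lies in $[2^k,2^{k+1})$, we can write any vector as
$$x=\sum_{k\ge0}x^*(2^k)\,\xi_k,\qquad\|\xi_k\|_\infty\le1,\quad|\operatorname{supp}\xi_k|\le2^k,\quad\operatorname{supp}\xi_k\subset\operatorname{supp}x.\tag{9}$$

**Proposition 8.** For $0<\varepsilon<1$ there are $r$ and $\eta>0$, depending only on $\theta$ and $\varepsilon$, such that every admissible $\eta$-thin $B$ admits a partition into $r$ sets with the following property. Suppose $\|\zeta\|_\infty\le1$ and $\zeta$ is supported on at most $N$ points of one part. Then there is $\tilde\zeta\in\mathbb R^n$ with
$$\|\tilde\zeta\|_\gamma\le\varepsilon N^{1/\gamma},\qquad\|\tilde\zeta\|_\sigma\le\varepsilon N^{1/\sigma},\qquad\|B^t(\zeta-\tilde\zeta)\|_\sigma\le\varepsilon N^{1/\sigma}.$$

*Proof.* **Step 1: small coordinates.** Put $e_0=1/(1-\theta)-\gamma>0$. We claim that
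$$\|w\|_\infty\le a\le1\quad\Longrightarrow\quad\Psi(Bw)\le Ca^{e_0}\|w\|_\gamma^\gamma.\tag{10}$$
Let $s=\|w\|_\gamma^\gamma/a^\gamma$, so that $w^*(2^k)\le a\min(1,(s/2^k)^{1/\gamma})$. Use (1), (9) and $\theta\le1-\theta<1/\gamma$ to get
$$m\,(Bw)^*(m)\le\sum_kw^*(2^k)\big(2^{k(1-\theta)}m^\theta+2^{k\theta}m^{1-\theta}\big)\le Ca\big(s^{1-\theta}m^\theta+s^\theta m^{1-\theta}\big).$$
For $b\in\{\theta,1-\theta\}$ we have $b\sigma\ge2$. Comparison with an integral gives
$$\sum_{m\ge1}\min\big(1,(a(s/m)^b)^\sigma\big)\le2a^{1/b}s.$$
Hence $\Psi(Bw)\le Ca^{1/(1-\theta)}s$, which is (10).

**Step 2: a homogeneous inequality.** Let $a,\delta\in(0,1)$, and take the partition of Proposition 7. Suppose $Bu=z'+z''$. Split $u=v+w$, where $v$ consists of the coordinates of modulus greater than $a$. Then
$$\|v\|_1+|\operatorname{supp}v|\le2a^{-\gamma}\|u\|_\gamma^\gamma,\qquad\Psi(Bv)\le3^\sigma\big(\|z'\|_\gamma^\gamma+\|z''\|_\sigma^\sigma+\Psi(Bw)\big).$$
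By Proposition 7 and (10), every part $I$ satisfies
$$\begin{aligned}\#\{i\in I:|(Bu)_i|>2\}&\le\delta H(v)+\Psi(Bw)\\&\le C(a^{e_0}+\delta a^{-\gamma})\big(\|u\|_\gamma^\gamma+\|z'\|_\gamma^\gamma+\|z''\|_\sigma^\sigma\big).\end{aligned}$$
Put $\mu=(\varepsilon/(2\sigma))^\sigma$. Choose $a$, and then $\delta$, so that $C(a^{e_0}+\delta a^{-\gamma})\le\mu/3$.

For $u\ne0$, apply this estimate to $(u,z',z'')/t$, where
$$t=(\mu/m)^{1/\gamma}(\|u\|_\gamma+\|z'\|_\gamma)+(\mu/m)^{1/\sigma}\|z''\|_\sigma.$$
It shows that fewer than $m$ indices $i\in I$ have $|(Bu)_i|>2t$. That is, $(P_IBu)^*(m)\le2t$. Summing over $m\le N$ gives, for $\zeta$ as in the statement,
$$|\langle Bu,\zeta\rangle|\le\varepsilon\big(N^{1/\sigma}\|u\|_\gamma+N^{1/\sigma}\|z'\|_\gamma+N^{1/\gamma}\|z''\|_\sigma\big).\tag{11}$$

**Step 3: duality.** Inequality (11) bounds a linear functional on the subspace $\{(u,z',z''):Bu=z'+z''\}$. By the Hahn–Banach theorem there are vectors $h,y',y''$ with
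$$\|h\|_\sigma\le\varepsilon N^{1/\sigma},\qquad\|y'\|_\sigma\le\varepsilon N^{1/\sigma},\qquad\|y''\|_\gamma\le\varepsilon N^{1/\gamma},$$
such that $\langle Bu,\zeta\rangle=\langle u,h\rangle+\langle z',y'\rangle+\langle z'',y''\rangle$ on that subspace.

Taking $u=0$ and $z''=-z'$ shows that $y'=y''$. Call this vector $\tilde\zeta$. Then $h=B^t(\zeta-\tilde\zeta)$. ∎

## 6. Interpolation

Put $\Omega_{kl}=\min(2^{k/\gamma+l/\sigma},\,2^{k/\sigma+l/\gamma})$. The following is a discrete form of Boyd's interpolation argument [6].

**Lemma 9.** If $X$ has class $(\theta,A)$, then
$$\sum_{k,l\ge0}x^*(2^k)\,y^*(2^l)\,\Omega_{kl}\le CA\|x\|_X\|y\|_{X'}.$$

*Proof.* Consider the terms with $l=k+d$, for a fixed $d\ge0$. For them $\Omega_{kl}=2^{l-d/\gamma}$. There are at least $2^{l-1}$ integers $j\in(2^{l-1},2^l]$, and each satisfies $y^*(j)\ge y^*(2^l)$ and $(D_{2^d}x^*)(j)\ge x^*(2^k)$. So these terms sum to at most
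$$2\cdot2^{-d/\gamma}\langle D_{2^d}x^*,y^*\rangle\le2A\,2^{-d\theta/2}\|x\|_X\|y\|_{X'}.$$
Sum over $d$. For the terms with $k>l$, exchange the roles of $X$ and $X'$. ∎

**Proposition 10.** For $0<\varepsilon<1$ there is $r_1=r_1(\theta,\varepsilon)$ such that every admissible zero-diagonal $T$ admits a partition into $r_1$ sets $I$ with
$$\|P_ITP_I\|_X\le CA^2\varepsilon\,(1+\|T\|_X)$$
for every $X$ of class $(\theta,A)$.

*Proof.* Take $r$ and $\eta$ from Proposition 8, and apply Lemma 2 to $T$. For each resulting part $J$, apply Proposition 8 both to $B=P_JTP_J$ and to $B^t$. Refine $J$ by the two partitions obtained. This gives $r_1=r_0r^2$ parts, chosen independently of $X$.

Let $x,y$ be supported in one part $I\subset J$, with $\|x\|_X=\|y\|_{X'}=1$. As in (9), write
$$x=\sum_kx^*(2^k)\xi_k,\qquad y=\sum_ly^*(2^l)\zeta_l.$$
Let $\tilde\xi_k$ be the correction of $\xi_k$ given by Proposition 8 for $B^t$, with $N=2^k$. Let $\tilde\zeta_l$ be the correction of $\zeta_l$ for $B$, with $N=2^l$. Put
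$$\tilde x=\sum_kx^*(2^k)\tilde\xi_k,\qquad\tilde y=\sum_ly^*(2^l)\tilde\zeta_l.$$

If $\|\zeta\|_\infty\le1$ and $|\operatorname{supp}\zeta|\le2^l$, two applications of Hölder's inequality give $|\langle\tilde\xi_k,\zeta\rangle|\le\varepsilon\Omega_{kl}$. Decompose an arbitrary test vector by (9) and apply Lemma 9. Arguing in the same way for $\tilde y$, we obtain
$$\|\tilde x\|_X\le CA\varepsilon,\qquad\|\tilde y\|_{X'}\le CA\varepsilon.\tag{12}$$

Next, $|\langle B(\xi_k-\tilde\xi_k),\zeta_l-\tilde\zeta_l\rangle|$ has the two endpoint bounds
$$\|B(\xi_k-\tilde\xi_k)\|_\sigma\,\|\zeta_l-\tilde\zeta_l\|_\gamma\le2\varepsilon\,2^{k/\sigma+l/\gamma},$$
$$\|\xi_k-\tilde\xi_k\|_\gamma\,\|B^t(\zeta_l-\tilde\zeta_l)\|_\sigma\le2\varepsilon\,2^{k/\gamma+l/\sigma}.$$
It is therefore at most $2\varepsilon\Omega_{kl}$, and Lemma 9 gives
$$|\langle B(x-\tilde x),y-\tilde y\rangle|\le CA\varepsilon.\tag{13}$$

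Finally,
$$\langle Tx,y\rangle=\langle Bx,y\rangle=\langle B(x-\tilde x),y-\tilde y\rangle+\langle B\tilde x,y\rangle+\langle Bx,\tilde y\rangle-\langle B\tilde x,\tilde y\rangle.$$
The result follows from (12), (13) and $\|B\|_X\le\|T\|_X$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** First let $T\ne0$ be real, and let $X$ have class $(\theta,A)$. Averaging over permutations of $E$ shows that $\|1_E\|_X\|1_E\|_{X'}=|E|$. If $|F|\ge|E|\ge1$, the dilation bound gives
$$\|1_F\|_X\le2A(|F|/|E|)^{1-\theta}\|1_E\|_X.$$
If $|E|\ge|F|$, argue with $X'$ instead. In both cases, for $|u|\le1_F$ and $|v|\le1_E$,
$$|\langle Tu,v\rangle|\le2A\|T\|_X\,\omega(|E|,|F|).$$

Scale $T$ so that it is admissible and (1) is an equality for some nonempty $E,F$ and some $u,v$. This scaling does not depend on $X$, and it ensures that $1\le2A\|T\|_X$ for every $X$ of class $(\theta,A)$. Proposition 10, with a parameter $\varepsilon'$, now gives
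$$\|P_ITP_I\|_X\le CA^3\varepsilon'\|T\|_X.$$
Choose $\varepsilon'$ so that $CA^3\varepsilon'\le1/8$.

If $T$ is complex, its entrywise real and imaginary parts have norm at most $\|T\|_X$ on real vectors. Passing from real to complex vectors at most doubles the norm of a real matrix. So the common refinement of the two partitions satisfies $\|P_ITP_I\|_X\le\frac12\|T\|_X$.

In either case we have halved all the norms using $r_2=r_2(\theta,A)$ parts. Iterating $\lceil\log_2(1/\varepsilon)\rceil$ times proves the theorem with $c=\log_2r_2$. ∎

**Proof of Theorem A.** In finite dimensions, apply Theorem B with $\theta=\min(1/p,1-1/p)$ and $A=1$. On $\ell^p$, apply it to each compression $P_{[n]}TP_{[n]}$. A subsequence of the resulting colorings converges pointwise. Every finite subset $E$ of a limiting color class satisfies $\|P_ETP_E\|\le\varepsilon\|T\|$, and hence so does the whole class. ∎

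**Proof of Corollary C.** Note that $\|T-\Delta(T)\|\le2\|T\|$.

(1) Pave $T-\Delta(T)$ by $I_1,\dots,I_r$, and put $U=\sum_je^{2\pi ij/r}P_{I_j}$. The average equals $\sum_jP_{I_j}TP_{I_j}$. The norm of a block-diagonal operator on $\ell^p$ is the largest norm of its blocks.

(2) The functional $\chi\circ\Delta$ is a norm-one extension. Let $\Phi$ be any norm-one extension, and let $P$ be a coordinate projection with $\chi(P)=1$. For $S\in B(\ell^p)$ and $z\in\mathbb C$,
$$|1+z\,\Phi((1-P)S)|\le\|P+z(1-P)S\|\le(1+|z|^p\|S\|^p)^{1/p}.$$
Since $p>1$, letting $z\to0$ forces $\Phi((1-P)S)=0$. The same norm estimate for transposes, acting on the dual of $\ell^p$, gives $\Phi(S(1-P))=0$. Hence $\Phi(S)=\Phi(PSP)$.

Now pave $S=T-\Delta(T)$. One of the blocks has $\chi(P_I)=1$, so $|\Phi(S)|\le\varepsilon\|S\|$. Since $\varepsilon$ is arbitrary, $\Phi(T)=\chi(\Delta(T))$.

(3) Pave $T-\Delta(T)$ with $\varepsilon=1/(4\|T\|)$. Each compression of $T$ is then within $1/2$ of a diagonal operator whose inverse has norm at most $1$. The Neumann series gives the claim. ∎
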